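\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ball}{\mathbb B}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}

\title{\bf Scalar curvature and the conservation of heat\\ on complete K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yau proved that a complete Riemannian manifold with Ricci curvature bounded below is stochastically complete. We show that a lower bound on the \emph{scalar} curvature is enough for every complete K\"ahler metric on a Stein manifold, and for every complete polarised K\"ahler manifold. The scalar curvature may even tend to $-\infty$ at the sharp rate known for the Ricci curvature. No control on volume growth is assumed, and the volume can grow doubly exponentially under our hypotheses. The method also gives a sharp Cohn-Vossen inequality for complete K\"ahler metrics of finite volume on Stein manifolds of any dimension.
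\end{abstract}

\section{Introduction}
\label{intro}

\begin{thm}
\label{mainthm}
Let $(M,\omega)$ be a complete K\"ahler manifold whose scalar curvature is bounded below, and suppose either that $M$ is Stein or that $\omega$ is polarised. Then $M$ is stochastically complete. That is, the minimal heat kernel satisfies
\begin{equation}
\label{conservation}
\int_M p_t(x,y)\,dV(y)=1\qquad\text{for all }x\in M\text{ and }t>0.
\end{equation}
\end{thm}

All manifolds are connected, and $\omega$ is called \emph{polarised} if some positive multiple of its cohomology class is integral. Every exact K\"ahler form is polarised.

Property \eqref{conservation} says that Brownian motion does not reach infinity in finite time. If it holds for one pair $(x,t)$ then it holds for all, and it is equivalent to the uniqueness of bounded solutions of the heat equation \cite[Theorem 6.2]{Gsurvey}. By a theorem of Pigola, Rigoli and Setti \cite{PRS}, it is also equivalent to the weak form of the Omori--Yau maximum principle: for every $f\in C^2(M)$ that is bounded above, there are points $x_k$ with
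\begin{equation}
\label{WMP}
f(x_k)\to\sup_M f\qquad\text{and}\qquad \limsup_{k\to\infty}\Delta f(x_k)\le0 .
\end{equation}

Completeness alone does not imply \eqref{conservation}, as Azencott discovered \cite{Azencott}, and there are two standard geometric conditions that do. The first is a lower bound on the Ricci curvature. This is Yau's theorem \cite{Yau78}, which was sharpened by Ichihara \cite{Ichihara}, Varopoulos \cite{Varopoulos} and Hsu \cite{Hsu} to allow $\mathrm{Ric}\ge -G(r)^2$, where $r$ is the distance to a fixed point, $G$ is nondecreasing and $\int^\infty dr/G=\infty$. The second is Grigor'yan's condition \cite{Grigoryan} on the volume of geodesic balls,
\begin{equation}
\label{voltest}
\int^\infty\frac{R\,dR}{\log\Vol(B_R)}=\infty .
\end{equation}
On a Riemann surface the scalar curvature determines the Ricci curvature, which raises the question of whether the scalar curvature still suffices on K\"ahler manifolds of higher dimension. As far as we know, this was unknown even for metrics on $\C^2$. Neither of the two conditions can settle it (Remark \ref{volume_rmk}), and the corresponding Riemannian statement is false (Remark \ref{Riem_rmk}).

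Our method bounds the scalar curvature from above as well. Write $n$ for the complex dimension of $M$, and $S$ for the Riemannian scalar curvature. Fix $o\in M$, with holomorphic coordinates $z$ centred at $o$. Adapting the definition of Demailly \cite{DemSeshadri}, we let the \emph{Seshadri constant} $\ep(o)$ be the supremum of those $\gamma>0$ for which there is a smooth function $\psi\le0$ on $M\setminus\{o\}$ with
\begin{equation}
\label{seshadri}
\omega+\ddb\psi\ge0\quad\text{on }M\setminus\{o\},\qquad \psi-\gamma\log|z|^2\text{ bounded near }o .
\end{equation}
Cutting off a small multiple of $\log|z|^2$ shows that $\ep(o)\in(0,\infty]$, with a lower bound that depends only on the metric near $o$.

\begin{thm}
\label{CV}
Let $\omega$ be a complete K\"ahler metric on a Stein manifold $M$, and let $o\in M$. If the volume is finite and the negative part of $S$ is integrable, then $S$ is integrable and
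\begin{equation}
\label{CVineq}
\int_M S\,dV\le\frac{2n^2}{\ep(o)}\Vol(M).
\end{equation}
The constant $2n^2$ is optimal in every dimension. The volume is automatically finite if $\liminf_{x\to\infty}S(x)>2n^2/\ep(o)$.
\end{thm}

Section \ref{CVsect} contains a more general statement, which also covers polarised manifolds. Inequality \eqref{CVineq} is an analogue of the Cohn-Vossen inequality for surfaces. For a different analogue, proposed by Yau for manifolds of nonnegative Ricci curvature, see \cite{Yang}. For sharp systolic inequalities involving the scalar curvature of compact K\"ahler manifolds, see \cite{Tsiamis}.

Both theorems rest on the fact that the Ricci form $\rho$ of a K\"ahler metric is the curvature of a line bundle. Our conventions are that $dV=\omega^n/n!$ and that
\begin{equation}
\label{conventions}
\omega=ig_{j\bar k}\,dz^j\wedge d\bar z^k,\qquad
\rho=-\ddb\log\det(g_{j\bar k}),\qquad
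\Delta=2\operatorname{tr}_\omega\ddb,\qquad S=2\operatorname{tr}_\omega\rho .
\end{equation}
Thus a holomorphic $n$-form $s$ satisfies $\Delta\log|s|^2=S$ away from its zeros, and no other part of the curvature appears. We will construct a potential that plays the role of $\log|s|^2$, and whose exponential is integrable over the whole of $M$.

This leads to the following quantitative version of Theorem \ref{mainthm}. From now on $r$ is the distance to $o$, and $B_R=\{r<R\}$.

\begin{thm}
\label{mainthmstrong}
Let $(M,\omega)$ be a complete K\"ahler manifold, and suppose either that $M$ is Stein or that $\omega$ is polarised. Suppose that $S\ge-G(r)^2$ for some continuous nondecreasing function $G:[0,\infty)\to[1,\infty)$. Then there exists $C<\infty$ such that for all $t\ge1$ and $R>0$,
\begin{equation}
\label{mainest}
1-\int_{B_R}p_t(o,y)\,dV(y)\le Ct\left(\int_0^R\frac{dr}{G(r)}\right)^{-1}.
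\end{equation}
In particular, if $\int_0^\infty dr/G=\infty$ then $M$ is stochastically complete.
\end{thm}

Theorem \ref{mainthm} is the case in which $G$ is constant. The right-hand side of \eqref{mainest} is then a multiple of $t/R$, so any fixed proportion of the heat stays within a distance that is linear in time. Complex hyperbolic space shows that this rate cannot be improved.

\begin{rmk}
\label{sharp_rmk}
Theorem \ref{mainthmstrong} gives stochastic completeness when $S\ge-Cr^2(\log r)^2$ for large $r$, and the power of the logarithm cannot be raised. Indeed, for $\delta>0$ give the plane a metric $dr^2+a(r)^2d\vartheta^2$ with $a=\exp(r^2(\log r)^{1+\delta})$ for large $r$. Then $S=-2a''/a\ge-Cr^2(\log r)^{2+2\delta}$ for large $r$, while $f=-(\log r)^{-\delta}$ satisfies $\Delta f\to2\delta$ at infinity. Any negative extension of $f$ violates \eqref{WMP}. Products with $\C^{n-1}$ give Stein examples in all dimensions.
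\end{rmk}

\begin{rmk}
\label{Riem_rmk}
The theorems have no Riemannian counterpart. On $\R^2\times S^2$ consider a smooth complete metric
$$dr^2+a(r)^2d\vartheta^2+b(r)^2g_{S^2},\qquad\text{with }a=e^{r^3}\text{ and }b=r^{-3}\text{ for }r\ge1 .$$
Its scalar curvature is $2r^6+O(r^4)$, which tends to $+\infty$. However, the volume is infinite, and $\Delta(-1/r)=3-8r^{-3}$ for $r\geq1$, so \eqref{WMP} fails. This metric is even conformally K\"ahler, since dividing it by $b^2$ gives a product of two surfaces.
\end{rmk}

\begin{rmk}
\label{volume_rmk}
The hypotheses of Theorem \ref{mainthm} imply neither a lower Ricci bound nor \eqref{voltest}. Let
$$M=\{(z,w)\in\C\times\C^2:0<|w|^2<1-|z|^2\},\qquad y=\log\frac{1-|z|^2}{|w|^2}\in(0,\infty),$$
and write $\omega_1=-\ddb\log(1-|z|^2)$ and $\omega_2=\ddb\log|w|^2$ for the pull-backs of a hyperbolic metric on the disc $\mathbb D$ and a round metric on $\mathbb P^1$. The form
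$$\omega:=-\ddb\log y=\frac{\omega_1+\omega_2}{y}+\frac{i\,\partial y\wedge\bar\partial y}{y^2}$$
is K\"ahler and exact. It is complete, because $\log y$ has bounded gradient, and the projection to $\mathbb D\times\mathbb P^1$ is proper and has bounded differential on each set $\{|\log y|\le c\}$. From $\omega^3=6y^{-4}\omega_1\wedge\omega_2\wedge i\partial y\wedge\bar\partial y$ we find that
$$\rho=-4\omega-2\omega_1+2\omega_2 .$$
The Ricci eigenvalues are therefore $-4$ and $-4\pm2y$, and $S\equiv-24$.

Now take $o$ with $z=0$ and $y=1$. For large $L$, consider the points with $1\le y\le2$ whose coordinate $z$ is within hyperbolic distance $L$ of $0$. They fill a volume of at least $e^{cL}$, for some $c>0$. Each of them is within distance $C\log L$ of $o$, because we can travel radially in $w$ to the level $y=L^2$, move a bounded distance within that level, and return radially. Hence $\log\log\Vol(B_R)$ grows at least linearly in $R$.
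\end{rmk}

\begin{rmk}
\label{hyp_rmk}
The Stein and polarisation hypotheses can be relaxed in two ways. First, for stochastic completeness it is enough that some covering space of $M$ satisfies one of them, since a function violating \eqref{WMP} lifts to another one. By the Hurewicz theorem, this covers every complete K\"ahler manifold for which the periods of $\omega$ on $\pi_2(M)$ form a discrete group, and in particular every one with $\pi_2(M)=0$. Second, it is enough that $\omega$ is bounded below by some polarised K\"ahler form, which need not be complete (Remark \ref{dominate_rmk}). We have not been able to remove the hypothesis altogether, and we do not know whether Theorem \ref{mainthm} holds without it.
\end{rmk}

\section{Proof of the main theorem}
\label{mainsect}

We now prove Theorem \ref{mainthmstrong}, postponing two lemmas to Section \ref{lemmasect}. Complex geometry is used only to construct a potential $\sigma$ with $e^\sigma\in L^1(M)$ and $\Delta\sigma\ge S-C$. The rest of the argument is Riemannian. We compare the resolvent of the Laplacian with $e^\sigma$ through an entropy estimate, in which the finiteness of $\int e^\sigma$ takes the place of a bound on the volume of balls.

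The use of integrable functions whose logarithm has Laplacian bounded below goes back to Yau \cite{Yau76} and Li and Yau \cite{LiYau}, who applied them to the scalar curvature of complete K\"ahler manifolds. Our potential is produced by the $L^2$ theory of H\"ormander, Demailly \cite{Dem82} and Ohsawa and Takegoshi \cite{OT}. To handle irrational classes on Stein manifolds we use the iteration by which Berndtsson and P\u aun proved their $L^{2/m}$ extension theorem \cite[Theorem 0.3]{BP}.

Integrals are taken with respect to $dV$ unless another measure is shown.

\subsection{Reduction of the problem}
\label{reduction_sect}

If $M$ is compact then the left-hand side of \eqref{mainest} vanishes for large $R$, and the estimate is trivial. We therefore assume that $M$ is noncompact, and we begin by replacing the heat equation by an elliptic equation.

Fix a function $\phi\in C_c^\infty(B_1)$ with $\phi\ge0$ and $\int\phi=1$. For each integer $k\ge2$, fix a smoothly bounded domain $D_k$ with $\overline{B_k}\subset D_k\Subset B_{k+1}$. Given $t\ge1$, let $u_k\in C^\infty(\overline{D_k})$ solve
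\begin{equation}
\label{ueq}
\left\{
\begin{array}{ll}
\Delta u_k=t^{-1}u_k-\phi&\text{in }D_k,\\
u_k=0&\text{on }\partial D_k,
\end{array}
\right.
\end{equation}
and extend it by zero to $M$. The maximum principle gives
\begin{equation}
\label{ubounds}
0\le u_k\le u_{k+1}\le t\sup\phi .
\end{equation}
The quantity to be estimated is the flux of $u_k$ out through $\partial D_k$, namely
$$c_k:=1-\frac1t\int_M u_k ,$$
which is nonincreasing in $k$.

\medskip
\noindent{\bf Claim:} We have $c_k>0$. Moreover, there is a constant $C$, independent of $k$, $t$ and $R$, such that
\begin{equation}
\label{claim}
1-\int_{B_R}p_t(o,y)\,dV(y)\le Cc_k\qquad\text{whenever }R\ge k+1 .
\end{equation}

\begin{proof}[Proof of Claim]
Let $h>0$ solve $\Delta h=t^{-1}h$ in $D_k$, with $h=1$ on $\partial D_k$. Then $1-h$ vanishes on the boundary and $(t^{-1}-\Delta)(1-h)=t^{-1}$. Pairing this with $u_k$ gives $\int\phi(1-h)=t^{-1}\int u_k$, that is,
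$$c_k=\int\phi h>0 .$$
Since $0<t^{-1}\le1$, the elliptic Harnack inequality on the fixed set $B_2\subset D_k$ then gives $h(o)\le Cc_k$.

The function $v(x,s)=1-\int_{B_R}p_s(x,y)\,dV(y)$ solves the heat equation and is at most $1$. As $\overline{D_k}\subset B_R$, it is continuous on $\overline{D_k}\times[0,\infty)$ with initial value zero. The function $e^{s/t}h(x)$ also solves the heat equation, and it dominates $v$ on the parabolic boundary. Hence $v(o,t)\le e\,h(o)$, and \eqref{claim} follows.
\end{proof}

It is now enough to prove the following.

\begin{prop}
\label{key_prop}
In the setting of Theorem \ref{mainthmstrong}, with $M$ noncompact, there exists $C<\infty$ such that for all $t\ge1$ and all integers $N\ge2$,
\begin{equation}
\label{keyest}
c_N\sum_{j=1}^{N-1}\frac1{G(j+3)}\le Ct .
\end{equation}
\end{prop}

Indeed, for $R<3$ the estimate \eqref{mainest} holds with $C=3$, because $G\ge1$. For $R\ge3$ we take $N=\lfloor R\rfloor-1$. Then
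$$\int_0^R\frac{dr}{G}\le4+\int_4^{N+3}\frac{dr}{G}\le\big(1+4G(4)\big)\sum_{j=1}^{N-1}\frac1{G(j+3)},$$
and \eqref{mainest} follows from \eqref{claim} and \eqref{keyest}.

\subsection{The potential function and its exponential integrability}

The next lemma is the only place in which the K\"ahler condition is used. It makes no assumption on curvature.

\begin{lemma}
\label{lem:potential}
Let $(M,\omega)$ be a K\"ahler manifold, let $o\in M$, and let $m>n/\ep(o)$ be a real number. Suppose either that $M$ is Stein, or that $M$ admits some complete K\"ahler metric and the class $[m\omega/2\pi]$ is integral. Then there exists $\sigma\in L^1_{loc}(M)$ with
\begin{equation}
\label{potential}
\ddb\sigma\ge\rho-m\omega\quad\text{as currents},\qquad\text{and}\qquad\int_Me^\sigma=1 .
\end{equation}
\end{lemma}

Under either hypothesis of Theorem \ref{mainthmstrong} there is a number $m$ to which the lemma applies. We fix one, together with the corresponding $\sigma$. Taking the trace in \eqref{potential} and using \eqref{conventions}, we obtain
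\begin{equation}
\label{trace}
\Delta\sigma\ge V:=S-2nm
\end{equation}
in the sense of distributions. Multiplying $G$ by $\sqrt{1+2nm}$ changes only the constant in \eqref{keyest}, so we may assume that
\begin{equation}
\label{VG}
V\ge-G(r)^2 .
\end{equation}

\begin{rmk}
\label{dominate_rmk}
Suppose instead that $\omega$ is complete and that $\omega\ge\omega'$ for some polarised K\"ahler form $\omega'$. Applying the lemma to $\omega'$ gives a number $m$ and a potential $\sigma'$. Then $\sigma=\sigma'+\log((\omega')^n/\omega^n)$ satisfies \eqref{potential} for $\omega$, and the rest of the proof is unchanged.
\end{rmk}

The potential may have poles. In order to integrate by parts we will use the following standard approximation.

\begin{lemma}
\label{lem:smooth}
Let $M$ be a noncompact Riemannian manifold, and suppose that $\sigma\in L^1_{loc}(M)$ satisfies $\Delta\sigma\ge V$ for some $V\in C^\infty(M)$. Then on each open set $U\Subset M$ there are smooth functions $\sigma_i$, uniformly bounded above, with $\Delta\sigma_i\ge V$, such that $\sigma_i\to\sigma$ in $L^1(U)$ and almost everywhere.
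\end{lemma}

\subsection{The entropy estimate}

For integers $j\ge0$ we define annuli and Lipschitz cut-off functions by
$$A_j:=B_{j+1}\setminus B_j,\qquad\zeta_j:=\min\{1,(j+1-r)_+\}.$$
Thus $\zeta_j=1$ on $B_j$, we have $|\nabla\zeta_j|\le1$, and $\nabla\zeta_j$ vanishes almost everywhere outside $A_j$. By completeness, $\zeta_j$ has compact support.

We claim that for every $k\ge2$,
\begin{equation}
\label{entropy}
\int_{D_k}\frac{|\nabla u_k|^2}{u_k+e^\sigma}\le C_0t+6\int_{B_{k+2}}G(r)^2(u_k+e^\sigma),
\qquad C_0:=2\sup\phi+2\int\phi|\sigma| .
\end{equation}
We first prove this for an arbitrary smooth function $\sigma$ on $B_{k+3}$ with $\Delta\sigma\ge-G(r)^2$. Write $u=u_k$ and $\mu=e^\sigma$, and consider
$$f:=\log(u+\mu)-\sigma=\log(1+ue^{-\sigma}).$$
This function vanishes on $\partial D_k$, and $0\le f\le\log(1+u)+|\sigma|\le u+|\sigma|$. Testing \eqref{ueq} against $f$, and using \eqref{ubounds} and $t\ge1$, gives
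$$\int_{D_k}\langle\nabla u,\nabla f\rangle=\int_{D_k}(\phi-t^{-1}u)f\le\int\phi f\le\frac{C_0t}2 .$$
Testing the inequality for $\sigma$ against $u$ gives
$$\int_{D_k}\langle\nabla u,\nabla\sigma\rangle=-\int_{D_k}u\,\Delta\sigma\le\int_{D_k}G(r)^2u .$$
The sum of the two integrands on the left is
$$\frac{\langle\nabla u,\nabla u+\nabla\mu\rangle}{u+\mu}\ge\frac{|\nabla u|^2-|\nabla\mu|^2}{2(u+\mu)}\ge\frac{|\nabla u|^2}{2(u+\mu)}-\frac12\mu|\nabla\sigma|^2 ,$$
and therefore
\begin{equation}
\label{entropy1}
\int_{D_k}\frac{|\nabla u|^2}{u+\mu}\le C_0t+2\int_{D_k}G(r)^2u+\int_{D_k}\mu|\nabla\sigma|^2 .
\end{equation}
To control the last term we take $\zeta=\zeta_{k+1}$, which equals $1$ on $D_k$, and compute
$$\int\zeta^2G(r)^2\mu\ge-\int\zeta^2\mu\,\Delta\sigma
=\int\mu\left(\zeta^2|\nabla\sigma|^2+2\zeta\langle\nabla\zeta,\nabla\sigma\rangle\right)
\ge\frac12\int\zeta^2\mu|\nabla\sigma|^2-2\int\mu|\nabla\zeta|^2 .$$
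Since $|\nabla\zeta|\le1\le G$, this gives $\int_{D_k}\mu|\nabla\sigma|^2\le6\int_{B_{k+2}}G(r)^2\mu$. Together with \eqref{entropy1}, this proves \eqref{entropy} in the smooth case.

For our potential $\sigma$, we apply the smooth case to the functions $\sigma_i$ from Lemma \ref{lem:smooth} on $U=B_{k+3}$, as we may by \eqref{trace} and \eqref{VG}. The right-hand side of \eqref{entropy} converges because $\sigma_i\to\sigma$ and $e^{\sigma_i}\to e^\sigma$ in $L^1(U)$, and Fatou's lemma applies on the left. This establishes \eqref{entropy}.

\subsection{The flux through annuli}

To finish the proof of Proposition \ref{key_prop}, we bound the left-hand side of \eqref{entropy} from below in terms of $c_N$. Fix $N\ge2$ and define
$$a_j:=\int_{A_j}(u_N+e^\sigma)>0 .$$
Since $c_N>0$ we have $\int u_N\le t$, and so the exponential integrability in \eqref{potential} gives
\begin{equation}
\label{suma}
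\sum_{j=0}^\infty a_j\le t+1\le2t .
\end{equation}

Let $2\le k\le N$ and $1\le j\le k-1$. Then $\zeta_j$ is compactly supported in $D_k$, and equals $1$ on the support of $\phi$. By \eqref{ueq},
$$\int_{A_j}|\nabla u_k|\ge\int\langle\nabla u_k,\nabla\zeta_j\rangle=\int(\phi-t^{-1}u_k)\zeta_j\ge c_k\ge c_N .$$
As $u_k\le u_N$, the Cauchy--Schwarz inequality turns this into
$$\int_{A_j}\frac{|\nabla u_k|^2}{u_k+e^\sigma}\ge\frac{c_N^2}{a_j}.$$
Summing over $j$ and applying \eqref{entropy}, we obtain
\begin{equation}
\label{discrete}
c_N^2\sum_{j=1}^{k-1}\frac1{a_j}\le C_0t+6\sum_{j=0}^{k+1}G(j+1)^2a_j\qquad\text{for }2\le k\le N .
\end{equation}

When $G$ is constant, the case $k=N$ is all that is needed. In general we average over $k$, with weights chosen to cancel the growth of $G$ on the right. Put $w_k=G(k+2)^{-2}$ for $2\le k\le N$, and $w_{N+1}=0$. Multiply \eqref{discrete} by $w_k-w_{k+1}\ge0$, and sum over $2\le k\le N$. The term $1/a_j$ occurs when $k\ge j+1$, so it receives the total weight $w_{j+1}=G(j+3)^{-2}$. The term $C_0t$ receives the weight $w_2\le1$. The term $G(j+1)^2a_j$ occurs when $k\ge\max\{2,j-1\}$, so it receives a weight of at most $G(j+1)^{-2}$. Using \eqref{suma}, we arrive at
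$$c_N^2\sum_{j=1}^{N-1}\frac1{a_jG(j+3)^2}\le(C_0+12)t .$$
One more application of the Cauchy--Schwarz inequality and \eqref{suma} gives
$$\Bigg(c_N\sum_{j=1}^{N-1}\frac1{G(j+3)}\Bigg)^2\le\Bigg(c_N^2\sum_{j=1}^{N-1}\frac1{a_jG(j+3)^2}\Bigg)\sum_{j=1}^{N-1}a_j\le2(C_0+12)t^2 .$$
The constant $C_0$ does not depend on $t$ or $N$, so this is \eqref{keyest}.
\qed

\section{Proofs of lemmas}
\label{lemmasect}

The potential of Lemma \ref{lem:potential} will be built from holomorphic sections. The curvature of a Hermitian holomorphic line bundle means the real $(1,1)$-form $\Theta=-\ddb\log|e|^2$, where $e$ is a local holomorphic frame. Thus the canonical bundle $K$, with the metric induced by $\omega$, has curvature $-\rho$. By the Poincar\'e--Lelong formula, a nontrivial holomorphic section $s$ satisfies
\begin{equation}
\label{PL}
\ddb\log|s|^2\ge-\Theta
\end{equation}
as currents, with equality away from its zeros. Recall also that a closed real $(1,1)$-form $\Theta$ with $[\Theta/2\pi]$ integral is the curvature of some Hermitian holomorphic line bundle. Indeed, it is the curvature of a unitary connection on a smooth line bundle, and this connection defines a holomorphic structure because $\Theta$ has no $(0,2)$ part.

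After scaling, we may assume that the coordinates $z$ at $o$ identify a neighbourhood of $o$ with a neighbourhood of the closed unit ball $\overline\ball\subset\C^n$. The sections come from the following lemma, in which it is essential that $\Lambda$ does not depend on $X$ or $q$.

\begin{lemma}
\label{lem:extension}
Let $(M,\omega)$ be a K\"ahler manifold and let $m_0>n/\ep(o)$. Then there exists $\Lambda<\infty$ with the following property. Let $X\subset M$ be a connected open set containing $\overline\ball$, let $q\ge1$ be an integer, and let $L\to X$ be a Hermitian holomorphic line bundle with curvature $q\theta$, where $\theta\ge m_0\omega$. Write $E=K^q\otimes L$. Suppose that either
\begin{enumerate}
\item[(i)] $X$ admits a complete K\"ahler metric, $q=1$ and $W\equiv1$; or
\item[(ii)] $X$ is Stein, $q\ge2$ and $W=|s_0|^{-2(q-1)/q}$, where $s_0\in H^0(X,E)$ and $|s_0(o)|=1$.
\end{enumerate}
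Then there exists $s\in H^0(X,E)$ with $|s(o)|=1$ and $\int_X|s|^2W\le\Lambda$.
\end{lemma}

We first deduce Lemma \ref{lem:potential} from this statement.

\begin{proof}[Proof of Lemma \ref{lem:potential}]
It is enough to find $\sigma\in L^1_{loc}(M)$ satisfying the differential inequality in \eqref{potential} with $\int e^\sigma<\infty$, since we can then add a constant.

Suppose first that $M$ admits a complete K\"ahler metric and that $[m\omega/2\pi]$ is integral. We apply case (i) of Lemma \ref{lem:extension} with $X=M$, $m_0=m$ and $\theta=m\omega$. By \eqref{PL}, the function $\sigma=\log|s|^2$ is as required.

Now suppose that $M$ is Stein. Choose $m_0$ with $n/\ep(o)<m_0<m$, and let $\Lambda$ be the corresponding constant. Taking components of regular sublevel sets of a strictly plurisubharmonic exhaustion, we can exhaust $M$ by smoothly bounded, connected Stein domains
$$\overline\ball\subset X_1\Subset X_2\Subset\cdots .$$
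Fix $j$. The space $H^2(X_{j+1},\R)$ has finite dimension and is spanned by integral classes. By Cartan's Theorem B, each integral class is the Chern class of a holomorphic line bundle, so this space has a basis represented by closed real $(1,1)$-forms. Adding a small linear combination of these forms to $\frac12(m_0+m)\omega$, we obtain a closed real $(1,1)$-form $\theta$ on $X_{j+1}$ such that $[\theta/2\pi]$ is rational and
$$m_0\omega\le\theta\le m\omega\qquad\text{on }X_j .$$
For some $q\ge2$, the form $q\theta$ is then the curvature of a Hermitian holomorphic line bundle $L\to X_{j+1}$. With $E=K^q\otimes L$, define
$$I:=\inf\left\{\int_{X_j}|s|^{2/q}\ :\ s\in H^0(X_j,E),\ |s(o)|=1\right\}.$$
By Cartan's Theorem A there is a section of $E$ over $X_{j+1}$ that does not vanish at $o$, so $I<\infty$. Given any competitor $s_0$ for this infimum, case (ii) of Lemma \ref{lem:extension} provides another competitor $s$, and H\"older's inequality gives
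$$I\le\int_{X_j}|s|^{2/q}\le\Bigg(\int_{X_j}|s|^2W\Bigg)^{1/q}\Bigg(\int_{X_j}W^{-1/(q-1)}\Bigg)^{1-1/q}\le\Lambda^{1/q}\Bigg(\int_{X_j}|s_0|^{2/q}\Bigg)^{1-1/q}.$$
Taking the infimum over $s_0$ yields $I\le\Lambda^{1/q}I^{1-1/q}$, and hence $I\le\Lambda$. We can therefore choose a competitor $s$ for which $\sigma_j:=\frac1q\log|s|^2$ satisfies
$$\sigma_j(o)=0,\qquad\int_{X_j}e^{\sigma_j}\le2\Lambda,\qquad\ddb\sigma_j\ge\rho-\theta\ge\rho-m\omega\quad\text{on }X_j ,$$
where we have used \eqref{PL} again.

It remains to let $j\to\infty$. Near any point of $M$ there is a smooth function $\beta$, independent of $j$, such that $\sigma_j+\beta$ is plurisubharmonic for large $j$. The mean value inequality for $e^{\sigma_j+\beta}$ shows that the $\sigma_j$ are locally uniformly bounded above. Since $M$ is connected, the compactness theorem for subharmonic functions \cite[Theorem 3.2.12]{Hormander} implies that either $\sigma_j\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{loc}(M)$. The first alternative is excluded by $\sigma_j(o)=0$. The limit $\sigma$ inherits the differential inequality, and $\int e^\sigma\le2\Lambda$ by Fatou's lemma.
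\end{proof}

The proof of Lemma \ref{lem:extension} combines two theorems in the usual way. The first is Demailly's version of H\"ormander's estimate \cite[Th\'eor\`eme 4.1]{Dem82}.

\begin{thm}
\label{thm:dbar}
Let $Y$ be a complex manifold of dimension $n$ that admits a complete K\"ahler metric, and let $\omega$ be any K\"ahler metric on $Y$. Let $F\to Y$ be a holomorphic line bundle with a smooth Hermitian metric whose curvature is at least $\delta\omega$, where $\delta>0$. Then for every $\bar\partial$-closed, square integrable, $F$-valued $(n,1)$-form $\alpha$, there is an $F$-valued $(n,0)$-form $\xi$ with $\bar\partial\xi=\alpha$ and $\|\xi\|_{L^2}^2\le\delta^{-1}\|\alpha\|_{L^2}^2$.
\end{thm}

The second is the Ohsawa--Takegoshi theorem \cite{OT}, for extension from a point.

\begin{thm}
\label{thm:OT}
If $\varphi$ is plurisubharmonic on $\ball$ with $\varphi(0)=0$, then there is a holomorphic function $f$ on $\ball$ with $f(0)=1$ and $\int_\ball|f|^2e^{-\varphi}\,d\lambda\le C_n$. Here $\lambda$ is Lebesgue measure, and $C_n$ depends only on $n$.
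\end{thm}

\begin{proof}[Proof of Lemma \ref{lem:extension}]
Choose $\gamma>n/m_0$ and $\psi\le0$ satisfying \eqref{seshadri}, and set $\Psi=\frac n\gamma\psi$ and $\delta=m_0-\frac n\gamma>0$. Then $e^{-\Psi}\ge1$, the function $e^{-\Psi}$ is comparable to $|z|^{-2n}$ near $o$, and
\begin{equation}
\label{Psi}
m_0\omega+\ddb\Psi\ge\delta\omega\qquad\text{on }M\setminus\{o\}.
\end{equation}
Fix also $\chi\in C_c^\infty(\ball,[0,1])$ with $\chi=1$ near $o$. The constants $C$ below depend only on these choices and on $\omega$.

Write $F=K^{q-1}\otimes L$, so that sections of $E$ are $F$-valued $(n,0)$-forms. Let $Z$ be empty in case (i), and let it be the zero set of $s_0$ in case (ii). If we multiply the metric of $F$ by $W$, then by \eqref{PL} its curvature away from $Z$ becomes
\begin{equation}
\label{curvF}
\big(q\theta-(q-1)\rho\big)-\frac{q-1}q\big(q\theta-q\rho\big)=\theta ,
\end{equation}
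and on the whole of $X$ it is at least $\theta$ as a current.

We first construct a section over $\ball$. Take a holomorphic frame $e$ of $F$ over $\ball$ with $|e(o)|=1$, and define $\varphi$ by $e^{-\varphi}=|e|^2W$. Then $\varphi(0)=0$, and $\varphi$ is plurisubharmonic by what we have just seen. With $f$ from Theorem \ref{thm:OT} and $\kappa^2=\det(g_{j\bar k})(o)$, the section
$$\tilde s:=\kappa f\,dz^1\wedge\cdots\wedge dz^n\otimes e$$
satisfies
$$|\tilde s(o)|=1\qquad\text{and}\qquad\int_\ball|\tilde s|^2W=2^n\kappa^2\int_\ball|f|^2e^{-\varphi}\,d\lambda\le C .$$
Since $e^{-\Psi}$ is bounded on the support of $\bar\partial\chi$, the form $\alpha:=\bar\partial(\chi\tilde s)=\bar\partial\chi\wedge\tilde s$ satisfies $\int_X|\alpha|^2We^{-\Psi}\le C$.

Next we correct $\chi\tilde s$ on $Y:=X\setminus(Z\cup\{o\})$. The manifold $X\setminus Z$ admits a complete K\"ahler metric. In case (i) this is assumed, and in case (ii) it holds because the complement of a hypersurface in a Stein manifold is Stein. Adding a small positive multiple of $-\ddb\big(\chi\log(-\log|z|^2)\big)$ to such a metric gives a complete K\"ahler metric on $Y$. Over $Y$, the metric of $F$ multiplied by $We^{-\Psi}$ is smooth, and by \eqref{Psi} and \eqref{curvF} its curvature is $\theta+\ddb\Psi\ge\delta\omega$. Theorem \ref{thm:dbar} therefore gives a solution of $\bar\partial\xi=\alpha$ on $Y$ with
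\begin{equation}
\label{xi}
\int_Y|\xi|^2We^{-\Psi}\le C .
\end{equation}

The section $s:=\chi\tilde s-\xi$ is holomorphic on $Y$. Since $e^{-\Psi}\ge1$, it satisfies $\int_Y|s|^2W\le\Lambda$, with $\Lambda$ depending only on the choices made at the start. As $W$ is locally bounded below on $X$ by positive constants, $s$ is locally square integrable on $X$, so it extends holomorphically across the analytic set $Z\cup\{o\}$. Near $o$, the section $\xi=\tilde s-s$ is then holomorphic. It must vanish at $o$ by \eqref{xi}, because $|z|^{-2n}$ is not integrable there. Hence $|s(o)|=1$.
\end{proof}

Finally we prove the approximation lemma.

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
Choose open sets $U\Subset U'\Subset D\Subset M$, with $D$ connected and smoothly bounded. Let $\Gamma\ge0$ be the Dirichlet Green function of $-\Delta$ on $D$. Let $\nu$ be the restriction to $U'$ of the nonnegative Radon measure $\Delta\sigma-V$, and write $\Gamma\nu=\int\Gamma(\cdot,y)\,d\nu(y)$. The function $H=\sigma+\Gamma\nu$ satisfies $\Delta H=V$ on $U'$, so it is smooth there, after modification on a null set.

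By mollifying in charts, we can find nonnegative smooth functions $\nu_i$, supported in a fixed compact subset of $D$, that converge weakly to $\nu$ as measures. The map $y\mapsto\Gamma(\cdot,y)$ is continuous from $D$ to $L^1(D)$, so $\Gamma\nu_i\to\Gamma\nu$ in $L^1(D)$. The smooth functions $\sigma_i:=H-\Gamma\nu_i$ thus converge to $\sigma$ in $L^1(U)$, and a subsequence converges almost everywhere. On $U$ they satisfy $\sigma_i\le\sup_UH<\infty$ and $\Delta\sigma_i=V+\nu_i\ge V$.
\end{proof}

\section{Total scalar curvature results}
\label{CVsect}

We will deduce Theorem \ref{CV} from the following statement. Once the potential is available, its proof is the integration by parts of \cite{Yau76, LiYau}.

\begin{thm}
\label{CVstrong}
Let $(M,\omega)$ be a complete noncompact K\"ahler manifold, let $o\in M$, and let $m>n/\ep(o)$. Suppose either that $M$ is Stein or that $[m\omega/2\pi]$ is integral. Then
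\begin{equation}
\label{CVstrongineq}
\int_M(S-2nm)_+\le\int_M(2nm-S)_+ .
\end{equation}
In particular, if $\liminf_{x\to\infty}S(x)>2nm$, then $M$ has finite volume and $S$ is integrable.
\end{thm}

\begin{proof}
Take $\sigma$ from Lemma \ref{lem:potential}, so that $\Delta\sigma\ge V=S-2nm$. For $\delta>0$ let $\Phi(x)=e^x/(e^x+\delta)$, and note that $\Phi'>0$ and $\Phi^2/\Phi'=e^x/\delta$. If $\sigma$ is smooth, then
$$\int\zeta_k^2\Phi(\sigma)V\le-\int\Big(\zeta_k^2\Phi'(\sigma)|\nabla\sigma|^2+2\zeta_k\Phi(\sigma)\langle\nabla\zeta_k,\nabla\sigma\rangle\Big)
\le\int\frac{\Phi(\sigma)^2}{\Phi'(\sigma)}|\nabla\zeta_k|^2\le\frac1\delta\int_{A_k}e^\sigma .$$
By Lemma \ref{lem:smooth} and dominated convergence, the inequality between the outer terms holds for our $\sigma$ too. Since $0\le\Phi\le1$, it follows that
$$\int\zeta_k^2\Phi(\sigma)V_+\le\int_M(-V)_++\frac1\delta\int_{A_k}e^\sigma .$$
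The last term tends to zero as $k\to\infty$, because $e^\sigma$ is integrable. Letting $k\to\infty$ and then $\delta\downarrow0$, we obtain \eqref{CVstrongineq} by monotone convergence.

If $\liminf_{x\to\infty}S(x)>2nm$, then $V$ is bounded below by a positive constant outside a compact set. The right-hand side of \eqref{CVstrongineq} is then finite, so $V$ is integrable and the volume is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CV}]
If the volume is finite and the negative part of $S$ is integrable, then the right-hand side of \eqref{CVstrongineq} is finite. Hence $S$ is integrable and $\int_MS\le2nm\Vol(M)$ for every $m>n/\ep(o)$, which gives \eqref{CVineq}. The last assertion of Theorem \ref{CV} follows from the last assertion of Theorem \ref{CVstrong}, with $m$ close to $n/\ep(o)$.

To see that the constant is optimal, let $x=\log|z|^2$ on $\C^n$, and define $\tau\in[0,1)$ by
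$$|z|^2=\frac{\tau}{1-\tau}\,e^{1/(1-\tau)},\qquad\text{so that}\qquad\frac{d\tau}{dx}=\tau(1-\tau)^2 .$$
Let $P(x)=\int_{-\infty}^x\tau$ and $\omega=\ddb P$. Since $\tau$ is a smooth function of $|z|^2$ with a simple zero at the origin, $\omega$ is a K\"ahler metric on $\C^n$. It is complete, because the radial arclength element is $(2\tau)^{-1/2}(1-\tau)^{-1}d\tau$. Its volume is finite, and is distributed in proportion to $\tau^{n-1}d\tau$. From $\det(g_{j\bar k})=e^{-nx}\tau^n(1-\tau)^2$ we compute
$$S=2\tau^{1-n}\frac{d^2}{d\tau^2}\Big(\tau^n-\tau^n(1-\tau)^2\Big)=2(n+1)\big(2n-(n+2)\tau\big).$$
The average of $\tau$ is $n/(n+1)$, so the average of $S$ is $2n^2$. For each $\gamma\in(0,1)$, the function $\gamma x-P(x)$ is bounded above, and after subtracting a constant it is an admissible $\psi$ in \eqref{seshadri}. Hence $\ep(0)\ge1$, and so equality holds in \eqref{CVineq} for this metric.
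\end{proof}

\end{document}
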